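\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\vC}{\mathcal{C}}
\newcommand{\vE}{\mathcal{E}}
\newcommand{\vO}{\mathcal{O}}
\newcommand{\vP}{\mathcal{P}}
\newcommand{\vV}{\mathcal{V}}
\newcommand{\vW}{\mathcal{W}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\slim}{s-lim}
\newcommand{\Step}[1]{\par\medskip\noindent\textbf{#1}.\enspace}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
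\newtheorem{cond}[thm]{Condition}
\theoremstyle{definition}
\newtheorem{defns}[thm]{Definitions}
\numberwithin{equation}{section}

\title[Generalized asymptotic completeness]{Generalized asymptotic completeness for slowly decaying repulsive $N$-body systems on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yafaev discovered that pair-potentials decaying like $|x|^{-\mu}$, $\mu<1/2$, can produce scattering channels which are missing from the usual list. We determine all channels for $N$ particles on the line with repulsive pair-potentials. Some of the particles are charged and interact with each other through tails $c_{ij}|x|^{-\mu}$, while the remaining interactions are short-range. The result holds for every $N$ and every $\mu\in(0,1/2)$. In the additional channels charged particles push \emph{trains} of neutral ones. A train has size $t^{(1+\mu)/3}$, and its internal state is an eigenfunction of an Airy operator in a cone. We prove that the corresponding wave operators exist, that their ranges are orthogonal, and that together with the usual ones they are complete.
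\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Asymptotic completeness is the assertion that a system of $N$ particles eventually breaks up into independently moving bound clusters. For very slowly decaying forces it is false. In this paper we find what replaces it for a class of one-dimensional systems.

\subsection{Long-range completeness and its failure}

Consider
\begin{equation}\label{eq:H}
H=-\sum_{j=1}^N\frac1{2m_j}\Delta_{x_j}+\sum_{i<j}V_{ij}(x_i-x_j)
\end{equation}
with pair-potentials which at infinity are symbols of order $-\mu$. Completeness holds for $\mu>1$ by \cite{SS,Gr}, and with modified wave operators for $\mu>\sqrt3-1$ by \cite{En} for $N=3$ and by \cite{De} for all $N$.

Yafaev \cite{Ya1} showed that it can fail for three particles on the line when $\mu<1/2$. He constructed states in which two particles have the same asymptotic velocity without being bound. Their distance grows like $t^{(1+\mu)/3}$. See \cite{Ya2,Ya3} for a discussion of these channels and of the surrounding problems.

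This leaves the problem of \emph{generalized asymptotic completeness}: to list all channels of such a system, and to prove that they exhaust the continuous subspace. We know of no solution in a case where additional channels occur, even for $N=3$.

\subsection{A model of charged and neutral particles}

We take the particles on the line and all $V_{ij}$ bounded and repulsive. Any number of the particles may be \emph{charged}. Two charged particles have a potential with tail $c_{ij}|x|^{-\mu}$, $c_{ij}>0$, and all other pair-potentials are short-range. There are no bound clusters, so ordinary completeness would mean that all particles separate linearly in time.

The additional channels arise as follows. At time $t$ a charged particle feels a force of size $t^{-1-\mu}$ from the other charges. Suppose that some neutral particles are just ahead of it and have nearly the same velocity. At low relative energy a repulsive potential on the line reflects almost perfectly, so the charge pushes them along. In the accelerated frame they bounce on top of each other in a weak gravitational field. Balancing kinetic and potential energy gives the length $t^\alpha$, where throughout the paper
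\begin{equation*}
\alpha=(1+\mu)/3 .
\end{equation*}
The level spacing $t^{-2\alpha}$ is much larger than $t^{-1}$ exactly when $\mu<1/2$. In that case such a \emph{train} can follow an instantaneous eigenstate forever.

\subsection{Results for the model}

Our result, Theorem \ref{thm:main}, is that nothing else happens. Every state is asymptotically a superposition of explicit waves describing single particles and trains, each train being in one of its eigenstates. We need no condition on the masses, on the size of the potentials or on the energy.

For example let $N=3$, with particles $1$ and $2$ charged. Besides the free channels there are exactly four families of channels. They correspond to the orderings $1|23$, $32|1$, $2|13$ and $31|2$, and each family is indexed by the zeros of the Airy function.

\subsubsection{Concluding remarks}

Existence of the channels follows from Cook's method. For completeness there are three obstacles.
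\begin{enumerate}[1)]
\item A cluster with vanishing internal velocity is a priori only known to have size $\vO(t^{1-\mu})$, which is far above $t^\alpha$. Its energy is not conserved, and its classical motion is a billiard of falling balls, cf.\ \cite{Wo}.
\item At the scale $t^{1-\mu}$ there are classical orbits on which a train loses some of its neutral particles without any gain of relative asymptotic velocity. One has to show that no quantum states follow them.
\item With three or more charges the force on a train vanishes on a hypersurface of velocities. There the trains have other growth exponents, and it is not known beforehand that the hypersurface has probability zero.
\end{enumerate}
We handle them together by an induction on the size of the clusters. Repulsivity is used in an essential way. We make no claim about attractive tails or about $\mu=1/2$, and generalized completeness for arbitrary long-range potentials remains open.

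\subsection{Related literature and organization of the paper}

The closest work is \cite{Ya1}. The adiabatic mechanism and the exponent $\alpha$ come from there, and our channels are the $N$-body version of Yafaev's. For $N=3$, ordinary completeness below $\sqrt3-1$ is proved in \cite{Ge,Sk1,Sk2} under conditions which exclude additional channels. Kitada \cite{Ki} decomposes the continuous subspace according to the growth of the clusters, without identifying the motion in the additional channels.

We use Lavine's observable for repulsive systems \cite{La} and Graf's function \cite{Gr}. The idea that the uncertainty principle rules out unstable classical channels is taken from Herbst and Skibsted \cite{HS}. Products of cutoffs which are controlled one after another, as a substitute for energy conservation, appear in \cite{Sk3}.

Section \ref{sec:results} contains the conditions and the results. In Section \ref{sec:hard} we reduce to impenetrable particles, and in Section \ref{sec:exist} we construct the wave operators. Section \ref{sec:local} reduces completeness to a local time-dependent model. In Section \ref{sec:cut} we develop the localization method, and in Section \ref{sec:size} we use it to bound the size of the clusters. The proof is finished in Section \ref{sec:proof}.

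\section{$N$-body Hamiltonians, notation and results}\label{sec:results}

\subsection{Repulsive $N$-body Hamiltonians on the line}

We equip $\bX=\R^N$ with the inner product $\sum_jm_jx_jx_j'$. Gradients and Lebesgue measures refer to this metric. With $p=-\ii\nabla$ the operator \eqref{eq:H} reads $H=\frac12p^2+V$ on $L^2(\bX)$. A subset of the particles is called \emph{charged}, and the others are called \emph{neutral}.

\begin{cond}\label{cond}
There are $\mu\in(0,1/2)$ and $\epsilon_1>0$ such that for all $i<j$:
\begin{enumerate}[(1)]
\item $V_{ij}\in C^1(\R)$ is real and not identically zero, $V_{ij}'$ is bounded, and $rV_{ij}'(r)\le0$.
\item $V_{ij}(r)=c_{ij}|r|^{-\mu}+\vO(|r|^{-3-\epsilon_1})$ as $|r|\to\infty$, where $c_{ij}>0$ if both $i$ and $j$ are charged and $c_{ij}=0$ otherwise.
\end{enumerate}
\end{cond}

Let $U(x)=\sum_{i<j}c_{ij}|x_i-x_j|^{-\mu}$. The hyperplanes $x_i=x_j$, called \emph{walls}, cut $\bX$ into $N!$ open \emph{chambers}.

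An \emph{ordered cluster decomposition} $a$ is an arrangement of the particles in a row, together with a division of the row into consecutive clusters $B$. Let $\bX_a$ be the space of configurations which are constant on each cluster, and let $\bX^B$ be the space of configurations of $B$ with centre of mass zero. We decompose orthogonally
\begin{equation*}
x=y\oplus x^a,\qquad y\in\bX_a,\quad x^a=(x^B)_B\in\textstyle\bigoplus_B\bX^B .
\end{equation*}
The corresponding momenta are $p_y$ and $p_B$, and we put $n_a=\dim\bX_a$ and $n_B=\dim\bX^B$. Let $\vC^B\subseteq\bX^B$ be the open cone where the particles of $B$ stand in the prescribed order. Let $Z_a\subseteq\bX_a$ be the open cone where the clusters do. For a fixed row, the sets $Z_a$ are the faces of the closed chamber. By $p_B^2$ we always mean minus the Dirichlet Laplacian on $\vC^B$.

Suppose that each cluster contains at most one charge, so that $U$ is smooth near $Z_a$. If $B$ contains the charge $c$, we let $d_B(x^B)$ be the position of $c$ relative to the centre of mass of $B$, and we put
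\begin{equation*}
F_B(y)=(\partial U/\partial x_c)(y),\qquad y\in Z_a .
\end{equation*}
The function $d_B$ is linear. An edge of $\vC^B$ is obtained by opening one gap of the row $B$. On this edge $d_B<0$ if $c$ is to the left of the gap, and $d_B>0$ otherwise.

\begin{defns}
\begin{enumerate}[1)]
\item A \emph{train} is a cluster of at least two particles which contains exactly one charge, placed at one of its ends. Then $|d_B|\ge c|x^B|$ on $\vC^B$ for some $c>0$, so the \emph{Airy operator}
\begin{equation*}
h_B=\tfrac12p_B^2+|d_B|\quad\text{on }L^2(\vC^B)
\end{equation*}
has compact resolvent. We fix an orthonormal basis of its eigenfunctions and extend them by zero to $\bX^B$.
\item If each cluster of $a$ is a single particle or a train, we let
\begin{equation*}
O_a=\{y\in Z_a\mid F_B(y)\,d_B>0\text{ on }\vC^B\text{ for each train }B\}.
\end{equation*}
This is the open cone where the charge of each train is pushed towards its neutral particles.
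\item A \emph{channel} $\beta$ consists of such an $a$ with $O_a\ne\emptyset$ and, for each train, one basis function $\varphi_B$, say $h_B\varphi_B=\lambda_B\varphi_B$. The channel is \emph{ordinary} if there are no trains.
\end{enumerate}
\end{defns}

Write $t^{[\gamma]}=t^\gamma$ for $\gamma>0$ and $t^{[0]}=\log t$. We introduce the finite sums
\begin{align*}
S(t,y)&=\frac{y^2}{2t}+\sum_{j\ge1,\ j\mu\le1}t^{[1-j\mu]}s_j(y/t),\\
S_B(t,y)&=\sum_{j\ge0,\ 2\alpha+j\mu\le1}t^{[1-2\alpha-j\mu]}s_{B,j}(y/t).
\end{align*}
Their coefficients are determined recursively by requiring that, for some $\delta>0$ and locally uniformly in $y/t$,
\begin{subequations}\label{eq:eik}
\begin{align}
\partial_tS+\tfrac12|\nabla S|^2+U(y)&=\vO(t^{-1-\delta}),\label{eq:eik1}\\
(\partial_t+\nabla S\cdot\nabla)S_B+|F_B(y)|^{2/3}&=\vO(t^{-1-\delta}).
\end{align}
\end{subequations}
No differential equation has to be solved, since $\partial_t+(y/t)\cdot\nabla$ annihilates functions of $y/t$. For instance $s_1=-U/(1-\mu)$. With sums and products taken over the trains, we put
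\begin{equation*}
S_\beta=S+\sum_B\lambda_BS_B,\qquad
\varphi_\beta(y,x^a)=\prod_B|F_B(y)|^{n_B/6}\varphi_B\big(|F_B(y)|^{1/3}x^B\big).
\end{equation*}
The motion in the channel $\beta$ is given by the isometries $J_\beta(t):L^2(O_a)\to L^2(\bX)$,
\begin{equation*}
(J_\beta(t)f)(x)=t^{-n_a/2}\,\e^{\ii S_\beta(t,y)}f(y/t)\,\varphi_\beta(y,x^a).
\end{equation*}

\subsubsection{General notation and two tools}

We write $\langle T\rangle_u=\langle u,Tu\rangle$ and $L^r_*=L^r([t_0,\infty),\dd t/t)$, where $t_0$ is large. A quantity is \emph{negligible} if its norm is $\vO(t^{-\delta})$ for some $\delta>0$. For self-adjoint operators $Q(t)$, or commuting tuples of them, we say that \emph{$Q\to0$ on $u$} if
\begin{equation*}
\forall\epsilon>0:\quad\lim_{t\to\infty}\|1_{[\epsilon,\infty)}(|Q(t)|)u(t)\|=0 .
\end{equation*}
We fix a smooth non-increasing $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$, such that $\theta(r)=\sqrt{-r\chi'(r)}$ is smooth.

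All our cones are convex, so the Dirichlet Laplacian has domain $H^2\cap H^1_0$, cf.\ \cite[Chapter 3]{Gv}. Its commutator with $\Re(X\cdot p)$ has no boundary term if the field $X$ is tangent to the walls. This applies in particular to the generator of dilations.

Graf's function, see \cite{Gr} and \cite[Lemma 5.2.7]{DG}, is a smooth function $R$ on $\bX^B$ with the following properties. The fields $\nabla R(q)-q$ and $(q\cdot\nabla)(\nabla R(q)-q)$ are bounded along with all their derivatives, and near each wall $R$ is independent of the normal coordinate. Hence $\tilde d_B=d_B\circ\nabla R$ satisfies:
\begin{equation}\label{eq:graf}
\begin{gathered}
\nabla\tilde d_B\text{ is tangent to the walls, and}\\
d_B-\tilde d_B,\ \ q\cdot\nabla(d_B-\tilde d_B)\ \text{ and all their derivatives are bounded.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:airy}
Let $B$ be a train and $\Lambda\ge1$. Then $h_B$ has at most $C\Lambda^C$ eigenvalues below $\Lambda$, and the corresponding normalized eigenfunctions obey
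\begin{equation*}
\|\e^{(|x|-C\Lambda)_+}\varphi\|_{H^1}\le C\Lambda,\qquad\|\langle x\rangle^j\varphi\|_{H^2}\le C_j\Lambda^{C_j}.
\end{equation*}
Moreover $\|d_Bu\|\le\|h_Bu\|$.
\end{lemma}

\begin{proof}
For the first assertion compare with $\frac12p^2+c|x|$ on all of $\bX^B$. The exponential bound follows from Agmon's identity
\begin{equation*}
\tfrac12\|\nabla(\e^F\varphi)\|^2+\big\langle|d_B|-\lambda-\tfrac12|\nabla F|^2\big\rangle_{\e^F\varphi}=0,
\end{equation*}
applied to truncations $F$ of $(|x|-C\Lambda)_+$. The $H^2$-bound then follows from the eigenvalue equation. Finally $\Re\langle|d_B|u,p_B^2u\rangle=\int|d_B||\nabla u|^2\ge0$, since $|d_B|$ is linear on the cone.
\end{proof}

\subsection{Results}

\begin{thm}\label{thm:main}
Suppose Condition \ref{cond}. For each channel $\beta$ the wave operator
\begin{equation*}
W_\beta=\slim_{t\to\infty}\e^{\ii tH}J_\beta(t):L^2(O_a)\to L^2(\bX)
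\end{equation*}
exists and is isometric. The ranges are mutually orthogonal, and
\begin{equation}\label{eq:complete}
\bigoplus_\beta\ran(W_\beta)=L^2(\bX).
\end{equation}
\end{thm}

The result for $t\to-\infty$ follows by complex conjugation.

\begin{corollary}
The ordinary channels are complete if and only if there is no neutral particle or there is at most one charged particle.
\end{corollary}

\begin{proof}
In these two cases there is no train, or all $F_B$ vanish. Otherwise put a neutral particle immediately to the right of the rightmost charge, and let these two form the only train. Then $O_a=Z_a$.
\end{proof}

\section{Reduction to impenetrable particles}\label{sec:hard}

Let $H_{\rm D}$ be the direct sum, over the chambers, of the operators $\frac12p^2+U$ with Dirichlet conditions. It acts on $L^2(\bX)$.

\begin{proposition}\label{prop:hard}
The limit $\slim_{t\to\infty}\e^{\ii tH}\e^{-\ii tH_{\rm D}}$ exists and is unitary.
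\end{proposition}

\begin{proof}
\Step{I} Let $k=1+\epsilon_1$ and $R\ge1$, and let $b$ be an even function with $b''(r)=(R+|r|)^{-k}$. For $u\in H^1(\R)$ put
\begin{align*}
\mathfrak q(u)&=\int\big(b''|u'|^2+\tfrac14b'''(|u|^2)'\big)\,\dd r,\\
\mathfrak n(u)&=\int b''\big(|u'|^2+(R+|r|)^{-2}|u|^2\big)\,\dd r .
\end{align*}
Write $I=\int(R+|r|)^{-k-2}|u|^2\,\dd r$. Integration by parts gives $\mathfrak q(u)\ge\int b''|u'|^2-\frac{k(k+1)}4I$. By expanding $\int b''\big|u'-\frac{(k+1)\operatorname{sgn}r}{2(R+|r|)}u\big|^2\ge0$ we get the Hardy inequality
\begin{equation*}
\int b''|u'|^2\,\dd r\ge\tfrac{(k+1)^2}4I-(k+1)R^{-k-1}|u(0)|^2 .
\end{equation*}
Hence, with constants independent of $R$,
\begin{equation}\label{eq:hardy}
\mathfrak q(u)\ge c\,\mathfrak n(u)-CR^{-k-1}|u(0)|^2 .
\end{equation}
Since $V_{ij}'\not\equiv0$, there is $L$ such that
\begin{equation*}
|u(0)|^2\le C\int_{-L}^L\big(|u'|^2+|rV_{ij}'||u|^2\big)\,\dd r\le C'R^k\Big(\mathfrak n(u)+\int|b'V_{ij}'||u|^2\,\dd r\Big).
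\end{equation*}
So for large $R$ the last term of \eqref{eq:hardy} is absorbed, once a fixed positive multiple of $\int|b'V_{ij}'||u|^2$ is added to $\mathfrak q(u)$.

\Step{II} Following \cite{La}, let $\phi=\sum_{i<j}m_im_jb(x_i-x_j)$ and $M=\Re(\nabla\phi\cdot p)$. The field $(\nabla\phi)_i=\sum_lm_lb'(x_i-x_l)$ is bounded and tangent to the walls. By convexity $(\nabla\phi)_i-(\nabla\phi)_j$ has the sign of $x_i-x_j$, and its modulus is at least $(m_i+m_j)|b'(x_i-x_j)|$. Therefore
\begin{equation*}
-\nabla\phi\cdot\nabla V\ge\sum_{i<j}(m_i+m_j)|b'V_{ij}'|(x_i-x_j),\qquad-\nabla\phi\cdot\nabla U\ge0 .
\end{equation*}
Let $\mathfrak q_{ij}$ and $\mathfrak n_{ij}$ be the above forms taken along the lines orthogonal to the wall $x_i=x_j$, with $r=x_i-x_j$, and integrated over the wall. The form $\ii[\frac12p^2,M]$ is a linear combination of the $\mathfrak q_{ij}$, with positive coefficients depending only on the masses. For large $R$ we conclude that $\ii[H,M]\ge c\sum\mathfrak n_{ij}$. The same holds for $H_{\rm D}$, since then $u(0)=0$ in \eqref{eq:hardy}. By integration,
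\begin{equation}\label{eq:smooth}
\sum_{i<j}\int_0^\infty\mathfrak n_{ij}(\e^{-\ii tK}\psi)\,\dd t\le C\|(K+1)^{1/2}\psi\|^2,\qquad K=H,\ H_{\rm D}.
\end{equation}

\Step{III} Let $J=\prod_{i<j}\big(1-\chi(|x_i-x_j|)\big)$. Its gradient is a sum of bounded fields, each normal to a wall and supported within a bounded distance of it. Also $|J(U-V)|\le C\sum\langle x_i-x_j\rangle^{-k-2}$. Thus
\begin{equation*}
|\langle H_{\rm D}\psi_1,J\psi_2\rangle-\langle J\psi_1,H\psi_2\rangle|\le C\sum_{i<j}\mathfrak n_{ij}(\psi_1)^{1/2}\mathfrak n_{ij}(\psi_2)^{1/2}.
\end{equation*}
By \eqref{eq:smooth} and the Cauchy criterion, $\e^{\ii tH_{\rm D}}J\e^{-\ii tH}$ and its adjoint converge strongly when placed between spectral projections onto bounded intervals. These projections can be removed, because $J$ maps each form domain boundedly into the other. Finally, for $\psi$ in the form domain, $\|\chi(|x_i-x_j|)\e^{-\ii tK}\psi\|^2$ is integrable and has a bounded derivative. Hence $(1-J)\e^{-\ii tK}\to0$ strongly. So the wave operators exist in both directions.
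\end{proof}

It suffices therefore to prove Theorem \ref{thm:main} for $H_{\rm D}$ in one fixed chamber. From now on $W_\beta$ refers to this operator.

\section{Existence of the channel wave operators}\label{sec:exist}

We need a version of $y/t$ which is almost constant along the flow of $\nabla S$. By recursion we determine
\begin{equation}\label{eq:eta}
\begin{gathered}
\eta(t,y)=y/t+\sum_{j\ge1,\ j\mu<1}t^{-j\mu}\eta_j(y/t)\quad\text{such that}\\
t(\partial_t+\nabla S\cdot\nabla)\eta=\vO(t^{-1}\log t).
\end{gathered}
\end{equation}
For $f$ supported in a fixed compact subset of $O_a$, for a small $r_0>0$ and for large $t$, let
\begin{equation*}
\tilde J_\beta(t)f=\chi\big(|x^a|/(r_0t)\big)\,\e^{\ii S_\beta+\ii\alpha|x^a|^2/(2t)}\,t^{-n_a/2}f(\eta)\,\varphi_\beta .
\end{equation*}
This function is supported in the closed chamber. Since $2\alpha<1$ we have $(\tilde J_\beta(t)-J_\beta(t))f\to0$.

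\begin{lemma}\label{lem:cook}
There are $\delta,C>0$ such that for all such $f\in H^2$, all $\Lambda\ge1$ and all channels on $a$ with $\max_B\lambda_B\le\Lambda$, the limit $W_\beta f$ exists, and for large $T$
\begin{equation*}
\|W_\beta f-\e^{\ii TH_{\rm D}}\tilde J_\beta(T)f\|\le C\Lambda^C\big(T^{-\delta}\|f\|+T^{-2/3}\|f\|_{H^1}+T^{-1}\|f\|_{H^2}\big).
\end{equation*}
\end{lemma}

\begin{proof}
In this proof all $\vO$-terms may contain a power of $\Lambda$. By Lemma \ref{lem:airy}, derivatives of the factor $\chi$ contribute by $\vO(t^{-2})\|f\|$. Let $\partial_\tau=\partial_t+\nabla S_\beta\cdot\nabla_y$ and $A=\Re\sum_Bx^B\cdot p_B$. We use \eqref{eq:eik} and
\begin{gather*}
U(x)=U(y)+\sum_BF_B(y)d_B+\vO(t^{-2-\mu}|x^a|^2),\\
\sum_B\big(\tfrac12p_B^2+F_Bd_B-\lambda_B|F_B|^{2/3}\big)\varphi_\beta=0 .
\end{gather*}
Apart from the phase and the factor $\chi$, the vector $(\ii\partial_t-H_{\rm D})\tilde J_\beta(t)f$ is then
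\begin{equation*}
\Big(\ii\partial_\tau+\tfrac\ii2\Delta S_\beta-\tfrac\alpha tA+\tfrac12\Delta_y+\vO(t^{-1-\delta})+\vO(t^{-2}|x^a|^2)\Big)\,t^{-n_a/2}f(\eta)\varphi_\beta .
\end{equation*}
Here $\Delta S_\beta=n_a/t+\vO(t^{-1-\mu})$, and the leading term cancels the derivative of $t^{-n_a/2}$. By homogeneity $\partial_\tau\log|F_B|=-3\alpha/t+\vO(t^{-1-\mu})$, and therefore $\|(\ii\partial_\tau-\frac\alpha tA)\varphi_\beta\|=\vO(t^{-1-\mu})$. Next $\partial_\tau\eta=\vO(t^{-5/3})$, by \eqref{eq:eta} and $2\alpha>2/3$. Each derivative in $\Delta_y$ gains a factor $t^{-1}$. Finally $t^{-2}\||x^a|^2\varphi_\beta\|=\vO(t^{2\alpha-2})$, which is integrable. We conclude by integration.
\end{proof}

By density each $W_\beta$ exists and is isometric. For channels with the same $a$ the ranges of the $J_\beta(t)$ are orthogonal. For different $a$ and compactly supported $f$, the functions $J_\beta(t)f$ concentrate in $x/t$ on disjoint compact sets. Hence the $W_\beta$ have orthogonal ranges, and it remains to prove \eqref{eq:complete}.

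\section{Asymptotic velocity and a local model}\label{sec:local}

Let $\psi\in H^1_0$ with $x\psi\in L^2$, and put $\psi(t)=\e^{-\ii tH_{\rm D}}\psi$. The pseudo-conformal identity
\begin{equation*}
\tfrac{\dd}{\dd t}\big(\tfrac12\|(x-tp)\psi(t)\|^2+t^2\langle U\rangle_{\psi(t)}\big)=(2-\mu)t\langle U\rangle_{\psi(t)}
\end{equation*}
and Gronwall's inequality give
\begin{equation}\label{eq:pc}
\|(p-x/t)\psi(t)\|\le Ct^{-\mu/2},\qquad\langle U(x/t)\rangle_{\psi(t)}\le C .
\end{equation}
Hence $\e^{\ii tH_{\rm D}}f(x/t)\e^{-\ii tH_{\rm D}}$ converges strongly for $f\in C_{\rm c}^\infty(\bX)$. Since $\|x\psi(t)\|\le Ct$, the limits define a resolution of the identity $\vP$ on the closed chamber. By the second bound of \eqref{eq:pc}, $\vP(Z_a)=0$ if some cluster of $a$ contains two charges.

Fix any other $a$ and a compact set $\Sigma_0\subseteq Z_a$. Choose a smooth compactly supported function $w$ of the positions of the \emph{charged} particles, with $w=U$ near $\Sigma_0$. If $U=0$ we take $w=0$. Our local model is
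\begin{equation*}
H_a(t)=\tfrac12p_y^2+\sum_B\tfrac12p_B^2+W,\quad W=t^{-\mu}w(x/t),\quad\text{on }L^2\Big(\bX_a\times\prod_B\vC^B\Big).
\end{equation*}
We define $S$ and $\eta$ on all of $\bX_a$ by using $t^{-\mu}w(y/t)$ in place of $U(y)$ in \eqref{eq:eik1} and \eqref{eq:eta}. This does not change them for $y/t$ near $\Sigma_0$. Put
\begin{equation*}
z=p_y-\nabla S=\e^{\ii S}p_y\e^{-\ii S}.
\end{equation*}

\begin{lemma}\label{lem:local}
Let $\Sigma\subseteq\Sigma_0$ be compact and $\psi\in\ran\vP(\Sigma)$. There is a solution of $\ii\partial_t\psi_a=H_a(t)\psi_a$ with $\psi_a(t)-\e^{-\ii tH_{\rm D}}\psi\to0$. Moreover
\begin{equation}\label{eq:apriori}
x^a/t,\quad\dist(y/t,\Sigma),\quad z,\quad p_B^2\quad\to0\ \text{ on }\psi_a .
\end{equation}
\end{lemma}

\begin{proof}
Let $f\in C_{\rm c}^\infty(\bX)$, $0\le f\le1$, be equal to one near $\Sigma$ and supported in its $\epsilon$-neighbourhood. For small $\epsilon$ the two models coincide on $\supp f(\cdot/t)$. Let $U_a(t)$ be the propagator of $H_a(t)$. By \eqref{eq:pc} and Cook's method, $U_a(t)^*f(x/t)\e^{-\ii tH_{\rm D}}$ converges strongly. This gives $\psi_a$ and the first two limits.

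Now approximate $\psi$ by a vector $\psi'$ obeying \eqref{eq:pc}, and put $u=f(x/t)\psi'(t)$. Then $\limsup\|u-\psi_a\|\le\|\psi'-\psi\|$, $\|zu\|\to0$ and $\limsup\|p_Bu\|\le\epsilon\|\psi'\|$. The other two limits follow.
\end{proof}

Suppose that a cluster $B$ with $n_B\ge1$ has no charge, or that $U=0$. Then $p_B^2$ is conserved and has trivial kernel, so \eqref{eq:apriori} forces $\psi=0$. We discard these cases. From now on $B$ runs over the clusters with $n_B\ge1$. Each of them has exactly one charge, and there is another charge outside it.

\subsection{The strength of the force on a cluster}

Put $\varepsilon=t^{-\mu}$. For small $\varepsilon$ the map $y/t\mapsto\eta$ is a diffeomorphism. So we can write
\begin{equation*}
(\partial W/\partial d_B)|_{x^a=0}=t^{-1-\mu}E_B(\varepsilon,\eta),
\end{equation*}
where $E_B$ is smooth and bounded along with its derivatives. Let $E_{B,j}(\eta)$ be its Taylor coefficients at $\varepsilon=0$. Note that $E_{B,0}=F_B$ near $\Sigma_0$. For a point of $\Sigma_0$, let $j_B$ be the least $j\ge0$ such that $E_{B,j}\ne0$ at this point or $(j+1)\mu\ge1/2$. We put
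\begin{equation*}
\nu_B=(j_B+1)\mu,\qquad\alpha_B=(1+\nu_B)/3 .
\end{equation*}
The values of the $j_B$ and the signs of the $E_{B,j_B}$ divide $\Sigma_0$ into finitely many Borel sets. By inner regularity of $\vP$ it suffices to treat the following situation, which is fixed for the rest of the paper:
\begin{equation}\label{eq:setting}
\Sigma\text{ is a compact subset of one of these sets, and }0\ne\psi\in\ran\vP(\Sigma).
\end{equation}

Let $e_B=\varepsilon^{-j_B}\big(E_B-\sum_{j<j_B}\varepsilon^jE_{B,j}\big)$. If $\nu_B<1/2$, then for small $\varepsilon$ this function has a fixed sign and is bounded away from zero on a neighbourhood $\vV$ of $\Sigma$. We change it outside $\vV$ so that this holds everywhere. We call such a cluster \emph{compressed} if $e_Bd_B>0$ on all edges of $\vC^B$. A compressed cluster is a train.

Let $g$ be the vector-valued function whose components are the $E_{B,j}$ with $j<j_B$, together with one smooth function which is $0$ on $\Sigma$ and $1$ outside $\vV$. Then $g(\eta)\to0$ on $\psi_a$. For $s>0$ we have
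\begin{equation}\label{eq:force}
\begin{gathered}
\partial W/\partial d_B=t^{-1-\nu_B}e_B+\vO(t^{-1-\mu-s})\\
\text{on }\ \Omega_s=\{|x^a|\le Ct^{1-s},\ |g(\eta)|\le Ct^{-s}\}.
\end{gathered}
\end{equation}

\section{Preliminary localization results}\label{sec:cut}

We use the Heisenberg derivative in logarithmic time, $\bD=t\partial_t+\ii t[H_a(t),\cdot\,]$.

\subsection{Cutoffs and admissible vectors}

For a cluster $B$, with $\nu=\nu_B$ and $q=t^{\nu-1}x^B$, we need three energies:
\begin{align*}
\vE^0_B&=p_B^2,\\
\vE^1_B&=\tfrac12p_B^2+t^{-2\nu}\big(e_B\,(d_B-\tilde d_B)(q)+C_0\big)&&\text{if }\nu<1/2,\\
\vE^2_B&=\tfrac12(p_B-\alpha_Bx^B/t)^2+t^{-1-\nu}e_B\,d_B(x^B)&&\text{if $B$ is compressed}.
\end{align*}
The constant $C_0$ is chosen to make the potential in $\vE_B^1$ non-negative. All three operators carry Dirichlet conditions, and $y$ enters only as a parameter.

\begin{defns}
Let $0\le\kappa<1/2$.
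\begin{enumerate}[1)]
\item A \emph{cutoff of order $\kappa$} is a family of operators of one of the following forms, where $f\in C_{\rm c}^\infty(\R)$ is real and $k=k(t)\ge t^{-\kappa}$:
\begin{itemize}
\item a real function $\varphi(t,x)$ with $|\partial_x^\gamma\varphi|\le Ct^{(\kappa-1)|\gamma|}$ for $|\gamma|\le2$;
\item $f(k^{-2}z^2)$;
\item $f(k^{-2}\vE_B^l)$, where $k\ge t^{-\nu_B}$ if $l=0,1$ and $k\le t^{-\nu_B}$ if $l=2$.
\end{itemize}
\item A bounded family of vectors $u(t)$ is \emph{admissible of order $\kappa$} if
\begin{equation}\label{eq:adm}
\begin{gathered}
(t\partial_t+\ii tH_a(t))u=\sum_iG_if_i+\text{negligible},\\
\|f_i\|\in L^2_*\cap L^\infty_*,\qquad\|G_iu\|\in L^2_*,
\end{gathered}
\end{equation}
for finitely many cutoffs $G_i$ of order $\kappa$. The equation is meant in Duhamel form.
\end{enumerate}
\end{defns}

\begin{lemma}\label{lem:comm}
A cutoff $G$ of order $\kappa$ obeys, for all Lipschitz functions $\varphi$ of $x$,
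\begin{equation}\label{eq:C}
\|[G,\varphi]\|\le Ct^\kappa\|\nabla\varphi\|_\infty,\qquad\|[G,p_y]\|\le Ct^{\kappa-1}.
\end{equation}
The commutator of any two cutoffs is negligible. These bounds are uniform in $k$.
\end{lemma}

\begin{proof}
Up to conjugation by $\e^{\ii S}$, the operator $f(k^{-2}z^2)$ is a convolution at the scale $1/k$, and it commutes with $z$. Since $\nabla^2S=\vO(t^{-1})$, it obeys \eqref{eq:C}. For $Q=k^{-2}\vE_B^l$ the forms $[Q,\varphi]$ and $[Q,p_y]$ are bounded by $Ck^{-1}\|\nabla\varphi\|_\infty(Q+1)$ and $Ct^{-1}(Q+1)$, respectively. So \eqref{eq:C} follows from the Helffer--Sj\"ostrand formula \cite[Appendix C]{DG}.

By \eqref{eq:C} we have $[G,z]=\vO(t^{\kappa-1})$. Hence $G$ has a negligible commutator with all cutoffs of the first two kinds. Energies of different clusters commute. It remains to consider $Q=k^{-2}\vE_B^l$ and $Q'=k'^{-2}\vE_B^{l'}$ with $l'<l$, so that $k'\ge t^{-\nu}$. By the resolvent identity it suffices to show that $(Q+1)^{-1}[Q',Q](Q+1)^{-1}$ is negligible.

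For $l=1$ the commutator of the two energies has the form $\Re(\vO(t^{-1-\nu})\cdot p_B)$, and we get the bound $Ct^{2\nu-1}$. For $l=2$ it is the sum of $t^{-1}$ times a quadratic form in $(p_B,x^B/t)$ and a linear form in these variables with coefficients $\vO(t^{-1-\nu})$. By Lemma \ref{lem:airy},
\begin{equation*}
\|(x^B/t)(Q+1)^{-1}\|\le Ct^\nu k^2\le Ck,
\end{equation*}
and hence $\|p_B(Q+1)^{-1}\|\le Ck$. This gives the bound
\begin{equation*}
C(kk')^{-2}(t^{-1}k^2+t^{-1-\nu}k)\le C't^{\nu+\kappa-1}.\qedhere
\end{equation*}
\end{proof}

Let $u$ solve \eqref{eq:adm}, and let $\Phi(t)$ be bounded and self-adjoint with all $[\Phi,G_i]$ negligible. By moving $G_i$ through $\Phi$ onto $u$ we obtain
\begin{equation}\label{eq:L1}
\big|t\tfrac{\dd}{\dd t}\langle\Phi\rangle_u-\langle\bD\Phi\rangle_u\big|\le\mathsf r\in L^1_* .
\end{equation}
The function $\mathsf r$ depends on $\Phi$ only through the bounds just assumed. In particular $\|u\|$ converges.

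The next lemma adds one cutoff to an admissible vector. It remains valid if $W$ is replaced by another real potential.

\begin{lemma}\label{lem:add}
Let $u$ be a bounded solution of \eqref{eq:adm}. Let $Q(t)\ge0$ be self-adjoint and $\lambda>0$, and suppose that $t^{-\lambda}Q\to0$ on $u$ along some sequence of times. Suppose that, uniformly in $1\le R\le t^\lambda$, the commutators $[\chi(Q/R),G_i]$ are negligible and
\begin{equation}\label{eq:rate}
\big(\bD\chi(Q/R)\big)u=-\theta(Q/R)(c+b)\theta(Q/R)u+\text{negligible},\qquad\|b\|\le\rho .
\end{equation}
Here $b$ is an operator, and the constants obey either $c+\rho<0$ or $c-\rho\ge\lambda$. Then $\chi(Q)u-u\to0$, and $\chi(Q)u$ solves an equation \eqref{eq:adm} with $\theta(Q)$ added to the $G_i$.
\end{lemma}

\begin{proof}
Since $|c|>\rho$, we get $\|\theta(Q)u\|\in L^2_*$ from \eqref{eq:L1} with $\Phi=\chi(Q)$. This and \eqref{eq:rate} give the last assertion. If $R$ depends on time, then \eqref{eq:rate} holds with $c$ replaced by $c-t\dot R/R$.

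Suppose $c+\rho<0$. For $t\ge T$ take $R=\max\{1,T^\lambda(t/T)^{c+\rho}\}$. Then $\langle1-\chi(Q/R)\rangle_u$ decreases, up to an integrable error which is independent of $T$. Thus
\begin{equation*}
\limsup_{t\to\infty}\langle1-\chi(Q)\rangle_u\le\langle1-\chi(T^{-\lambda}Q(T))\rangle_{u(T)}+C\int_T^\infty\mathsf r\,\frac{\dd t}t .
\end{equation*}
The right-hand side tends to zero along the given sequence.

Suppose $c-\rho\ge\lambda$, and take $R=(t/T)^\lambda$. Then $\langle1-\chi(Q/R)\rangle_u$ increases up to the same error, and it tends to zero along the sequence. So its value at $t=T$ is at most $C\int_T^\infty\mathsf r\,\dd t/t$.
\end{proof}

\subsection{Localization of the centres of mass}

For $0<s<1/2$ we write
\begin{equation*}
s^*=\min\{s+\mu,1/2\}.
\end{equation*}
The next lemma holds for the local model of any ordered cluster decomposition, with the same $w$.

\begin{lemma}\label{lem:Y}
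Let $u$ be a bounded solution of \eqref{eq:adm}, where the $G_i$ are bounded, self-adjoint and obey \eqref{eq:C} with an exponent $\bar s<1/2$. Suppose that $|x^a|\le Ct^{1-s}$ on $\supp u$. Let $\gamma$ be a smooth, possibly vector-valued function, bounded along with its derivatives. Suppose that $z\to0$ and $\gamma(\eta)\to0$ on $u$.
\begin{enumerate}[1)]
\item\label{Y1} We have $t^\kappa z\to0$ on $u$ for $\kappa<\min\{s+\mu,1-\bar s\}$. If $\omega\in\bX_a$ translates one cluster without charge, then $t^\kappa\,\omega\cdot z\to0$ on $u$ for all $\kappa<1-\bar s$.
\item\label{Y2} For $0<\kappa<\kappa'<s^*$ the vector $u'=\chi(t^{2\kappa}|\gamma(\eta)|^2)\chi(t^{2\kappa'}z^2)u$ solves \eqref{eq:adm} with two additional cutoffs of order $\kappa'$. Moreover $u'-u\to0$, and $zu'$ is negligible.
\item\label{Y3} If $t^\kappa\,\omega\cdot z\to0$ on $u$ for some $\omega\in\bX_a$ and some $\kappa>1-s^*$, then $(\omega\cdot\nabla\gamma)(y/t)\to0$ on $u$.
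\end{enumerate}
\end{lemma}

\begin{proof}
\Step{I} Conjugation by $\e^{\ii S}$ turns $z$ into $p_y$. It turns the part of the Hamiltonian which involves $y$ into
\begin{equation*}
\tfrac12p_y^2+\Re\big((y/t)\cdot p_y\big)+\Re(X\cdot p_y)+W_1,\qquad X=\nabla S-y/t .
\end{equation*}
Here $\nabla X=\vO(t^{-1-\mu})$. By \eqref{eq:eik1}, $\nabla_yW_1=\vO(t^{-1-\mu-s})$ for all $y$ and $|x^a|\le Ct^{1-s}$. Let $Q=t^{2\kappa}z^2$. The last two terms contribute to $(\bD\chi(Q/R))u$ by $\vO(t^{-\mu})$ and $\vO(t^{\kappa-\mu-s})$. So \eqref{eq:rate} holds with $c=2\kappa-2$ and $\rho=0$. Also $[\chi(Q/R),G_i]=\vO(t^{\kappa+\bar s-1})$. Lemma \ref{lem:add} applies with $\lambda=2\kappa$. Since the range of $\kappa$ is open, this proves the first part of \ref{Y1}.

For a cluster without charge, $W$ and $S-y^2/(2t)$ are constant in the direction $\omega$. So for $Q=t^{2\kappa}(\omega\cdot z)^2$ both error terms vanish. This gives the second part.

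\Step{II} By Step I we may replace $u$ by $\chi(t^{2\kappa'}z^2)u$, so that $\|zu\|\le Ct^{-\kappa'}$. For a function $\varphi(t,y)$,
\begin{equation}\label{eq:Dy}
\bD\varphi=t(\partial_t+\nabla S\cdot\nabla)\varphi+t\nabla\varphi\cdot z-\tfrac\ii2t\Delta\varphi .
\end{equation}
Let $Q=t^{2\kappa}|\gamma(\eta)|^2$. By \eqref{eq:eta} and \eqref{eq:Dy}, formula \eqref{eq:rate} holds with $c=2\kappa$, $\rho=0$ and the error $\vO(t^{\kappa-\kappa'}+t^{2\kappa-1})$. Lemma \ref{lem:add} with $\lambda=2\kappa$ gives \ref{Y2}.

\Step{III} Choose $\kappa_1\in(0,s^*)$ with $1-\kappa_1\le\kappa$. By \ref{Y2}, $t^{\kappa_1}\gamma(\eta(t,y))\to0$ on $u$. The operator $\exp(\ii t^{1-\kappa_1}\omega\cdot z)$ changes $u$ by $o(1)$, and up to a phase it is the translation by $t^{1-\kappa_1}\omega$. So also $t^{\kappa_1}\gamma(\eta(t,y+t^{1-\kappa_1}\omega))\to0$ on $u$. The difference of the two functions is $(\omega\cdot\nabla\gamma)(y/t)+o(1)$, uniformly in $y$.
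\end{proof}

\section{The size of the clusters}\label{sec:size}

The main result of this section is the following bound.

\begin{proposition}\label{prop:size}
Suppose \eqref{eq:setting}, and let $s\in(0,1/2)$ not be a multiple of $\mu$.
\begin{enumerate}[1)]
\item There is an admissible $u$ of order less than $s^*$ such that $u-\psi_a\to0$ and $|x^a|\le Ct^{1-s}$ on $\supp u$.
\item Each cluster with $\nu_B<s$ is compressed, and $t^{2\nu_B}\vE_B^2\to0$ on $\psi_a$.
\end{enumerate}
\end{proposition}

We prove it by increasing $s$ in steps. Call $u$ \emph{$s$-prepared} if it is admissible of order less than $s^*$, it is supported in $\Omega_s$, $zu$ is negligible and $u-\psi_a\to0$. If the proposition holds for $s$, then such a vector exists by Lemma \ref{lem:Y} \ref{Y2} with $\gamma=g$ and $\kappa=s$.

In the next three subsections $u$ is $s$-prepared, and we treat one cluster $B$. We drop the index $B$, so that $x$, $p$, $d$, $e$ and $\nu$ refer to this cluster. All cutoffs used there commute exactly with $y$ and with the positions of the other clusters, and they commute with $z$ up to $\vO(t^{-1})$. So they preserve the support in those variables and the bound on $zu$.

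Momentum cutoffs do not preserve the support in $x$. We therefore continue $W$ affinely in $d$ beyond $|d|=Ct^{1-s}$, without changing it on $\supp u$. Then $u$ still solves \eqref{eq:adm}, and by \eqref{eq:force}
\begin{equation}\label{eq:force2}
\nabla_xW=t^{-1-\nu}e\,\nabla d+\vO(t^{-1-\mu-s})\quad\text{for all }x .
\end{equation}
Each argument ends with a position cutoff at a scale $o(t^{1-s})$. The resulting vector is then admissible for the original $W$.

We verify \eqref{eq:rate} for $Q=k^{-2}\vE^l$, $l=1,2$, as follows. Suppose that, with $e$ regarded as a constant,
\begin{equation}\label{eq:DQ}
\bD Q=cQ+K+K',\qquad\pm K\le\tfrac\rho2(Q+1),
\end{equation}
where the forms $K'$ and $[K,Q]$ are negligible relative to $Q+1$. We insert this in the Helffer--Sj\"ostrand formula and commute $K$ once. This yields \eqref{eq:rate} with $b=Q^{-1/2}KQ^{-1/2}$, compressed to $\{Q\ge1\}$. The dependence on $e$ causes no harm. Indeed $\chi(Q/R)$ has two bounded derivatives with respect to $e$, so by \eqref{eq:eta} and \eqref{eq:Dy} it contributes by $\vO(t^{-\mu}+\|zu\|)$. For $R=1$ all remainders stay negligible after multiplication by $(Q+1)^{1/2}$.

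\subsection{Bound for a weak force}

\begin{lemma}\label{lem:weak}
We have $t^{2\kappa}p^2\to0$ on $u$ for $\kappa<\min\{\nu,s^*\}$. If $s<s'<\min\{\nu,s^*\}$, there is an $s$-prepared vector supported in $|x|\le Ct^{1-s'}$.
\end{lemma}

\begin{proof}
Let $Q=t^{2\kappa}p^2$. By \eqref{eq:C} and \eqref{eq:force2}, $t[W,\chi(Q/R)]$ is negligible. So Lemma \ref{lem:add} applies with $c=\lambda=2\kappa$ and $\rho=0$, the initial information being \eqref{eq:apriori}.

Now take $\kappa>s'$ and $u_1=\chi(Q)u$, so that $\|pu_1\|\le Ct^{-\kappa}$. For $u_1$ and the function $t^{2s'-2}x^2$, formula \eqref{eq:rate} holds with $c=2s'-2$, $\rho=0$ and the error $\vO(t^{s'-\kappa}+t^{2s'-1})$. We apply Lemma \ref{lem:add} with $\lambda=2s'$.
\end{proof}

\subsection{Bound at the critical scale}

Let
\begin{equation*}
q=t^{\nu-1}x,\qquad P=t^\nu p,\qquad v=P-(1-\nu)q .
\end{equation*}
For $\nu<1/2$ the commutator $[P,q]=\vO(t^{2\nu-1})$ is negligible.

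\begin{lemma}\label{lem:crit}
Suppose $s<\nu<s^*$. Then $B$ is compressed, and $t^{2\nu}\vE^2\to0$ on $\psi_a$ along a sequence of times. For each $\epsilon_0>0$ there is an $s$-prepared vector supported in $|q|\le\epsilon_0$.
\end{lemma}

\begin{proof}
Away from the walls, and up to a negligible force,
\begin{equation}\label{eq:damped}
\begin{gathered}
\bD q=v,\qquad\bD P=\nu P-e\nabla d,\qquad\bD v=-(1-2\nu)v-\nabla\vW,\\
\text{where }\ \vW(q)=e\,d(q)-\tfrac12\nu(1-\nu)q^2 .
\end{gathered}
\end{equation}
This is a damped motion in the potential $\vW$.

\Step{I} We first bound $P$ and $q$. Let $Q_1=M^{-2}t^{2\nu}\vE^1$. By \eqref{eq:graf}, formula \eqref{eq:DQ} holds with $c=2\nu$ and
\begin{equation*}
K=M^{-2}\big(-e\Re(\nabla\tilde d(q)\cdot P)+X_0(q)\big),
\end{equation*}
where $X_0$ and its gradient are bounded. Thus $\rho=C/M$. The form $[K,Q_1]$ is negligible, because $\nabla\tilde d$ is tangent to the walls. (This is the reason for using $\vE^1$ rather than $p^2$.) By Lemma \ref{lem:weak}, $t^{-\nu}Q_1\to0$ on $u$. So for large $M$, Lemma \ref{lem:add} applies with $\lambda=\nu$. Put $u_1=\chi(Q_1)u$.

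Next let $Q_2=q^2/M_1^2$. Up to a negligible term,
\begin{equation*}
\bD\chi(Q_2/R)=-\theta(Q_2/R)\big(2\nu-2+2|q|^{-2}q\cdot P\big)\theta(Q_2/R).
\end{equation*}
On $u_1$ we may replace $P$ by $P\chi(Q_1/2)$, which has norm at most $2M$. So \eqref{eq:rate} holds with $c=2\nu-2$ and $\rho=4M/M_1$. For large $M_1$, Lemma \ref{lem:add} with $\lambda=2\nu$ shows that $u_2=\chi(Q_2)u_1$ is $s$-prepared.

Let $r$ and $r_2$ be the right-hand sides of \eqref{eq:adm} for $u$ and $u_2$. Then
\begin{equation*}
r_2=\chi(Q_2)\big(\chi(Q_1)r+(\bD\chi(Q_1))u\big)+(\bD\chi(Q_2))u_1 .
\end{equation*}
The cutoffs in $Q_1$ absorb two factors of $P$, and the commutators arising when they are moved are negligible. Hence $\|P^2u_2\|$ is bounded, and $\|r_2\|+\|Pr_2\|\in L^2_*$.

\Step{II} We use the damping. The operator $v^2$ is a combination of $p^2$, $x^2$ and the generator of dilations, so no boundary terms occur in its derivative. With $L=\frac12v^2+\vW$ we get from \eqref{eq:damped}
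\begin{equation*}
t\tfrac{\dd}{\dd t}\langle L\rangle_{u_2}=-(1-2\nu)\|vu_2\|^2+\Re\langle vu_2,vr_2\rangle+2\Re\langle\vW u_2,r_2\rangle+\text{negligible}.
\end{equation*}
On $\supp u_2$ the function $\vW$ agrees with a cutoff, so the third term is in $L^1_*$ as in \eqref{eq:L1}. The second term is absorbed by the Cauchy--Schwarz inequality. Since $\langle L\rangle_{u_2}$ is bounded,
\begin{equation}\label{eq:v}
\|vu_2\|\in L^2_* .
\end{equation}

Call a point $q$ of the closed cone \emph{critical} if, for some $e$ in the closure of the range of $e_B$, the vector $\nabla\vW(q)$ is orthogonal to the open face containing $q$. This means that $\nu(1-\nu)q$ is the projection of $e\nabla d$ onto the span of that face. So the critical set consists of the origin and of finitely many disjoint compact radial segments. Each segment lies in a face other than the origin, and hence it avoids at least one wall.

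Let $q_1$ be non-critical. Let $f=f(e)$ be the projection of $\nabla\vW(q_1)$ onto the span of its face. For $\varphi\in C_{\rm c}^\infty$ supported near $q_1$, the vector $f$ is tangent to all walls meeting $\supp\varphi$, and $f\cdot\nabla\vW\ge c>0$ there. So \eqref{eq:damped} gives
\begin{equation*}
t\tfrac{\dd}{\dd t}\langle\varphi\,f\cdot v\,\varphi\rangle_{u_2}\le-\tfrac c2\|\varphi u_2\|^2+C\|vu_2\|^2+C\|r_2\|^2+\text{negligible}.
\end{equation*}
By a covering argument, $\|\varphi(q)u_2\|\in L^2_*$ for every $\varphi\in C_{\rm c}^\infty$ supported away from the critical set.

\Step{III} Choose disjointly supported functions $\chi_0,\chi_1,\dots\in C_{\rm c}^\infty$ as follows. The function $\chi_0$ equals one near the origin and is supported in $|q|\le\epsilon_0$, where $\epsilon_0$ is small. Each of the others equals one near one of the segments and vanishes near some wall. Up to a negligible term,
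\begin{equation*}
(\bD\chi_j(q))u_2=\nabla\chi_j\cdot vu_2 .
\end{equation*}
So by Step II each $\chi_ju_2$ is admissible. The same holds for $(1-\sum\chi_j)u_2$. Its norm converges and belongs to $L^2_*$, so it tends to zero.

We claim that $\chi_ju_2\to0$ for $j\ge1$. Split $B$ at a wall avoided by $\supp\chi_j$. One of the two parts has no charge. Extended by zero, $\chi_ju_2$ solves \eqref{eq:adm} in the local model of the refined decomposition, with the $G_i$ replaced by $\tilde\chi G_i\tilde\chi$. Here $\tilde\chi(q)$ equals one on $\supp\chi_j$ and vanishes near the removed wall.

These operators obey \eqref{eq:C} for the refined model, with some $\bar s<s^*$. The only new point is the commutator with $f\cdot p$, where $f$ is the edge that opens the removed gap. Let $\hat\chi(q)$ equal one on $\supp\tilde\chi$ and vanish near the removed wall. Then $\hat\chi f$ is tangent to all walls. So for $Q=k^{-2}\vE^l$, $l=0,1$, the form $[Q,\Re(\hat\chi f\cdot p)]$ is bounded by $Ct^{\nu-1}(Q+1)$, and this gives the required bound. (No cutoff with $l=2$ has been used for $B$, since $\nu>s$.)

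We can now apply Lemma \ref{lem:Y} in the refined model. Its variable $z$ tends to zero on $\chi_ju_2$, because the old $z$, $p$ and $x/t$ do. Let $\omega$ translate the part without charge. Near the relevant compact set, let $\gamma$ be the difference of the velocities of the two parts. Then $\gamma(\eta)\to0$ on $\chi_ju_2$, and $\omega\cdot\nabla\gamma$ is a non-zero constant there. By \ref{Y1}, $t^\kappa\omega\cdot z\to0$ for all $\kappa<1-\bar s$. Since $1-\bar s>1-s^*$, the claim follows from \ref{Y3}.

Consequently $u_0=\chi_0u_2$ is $s$-prepared. As $\epsilon_0$ is arbitrary, $q\to0$ on $\psi_a$.

\Step{IV} Suppose that $B$ is not compressed. Since $d$ vanishes on no edge, there is an edge vector $f$ with $e\,d(f)\le-c<0$. It points into the closed cone. So the boundary term in the derivative of $\langle f\cdot P\rangle_{u_0}$ is non-negative, being a positive multiple of $\int(f\cdot n)|\partial_nu_0|^2$ with $n$ the inner normal. By \eqref{eq:damped} and \eqref{eq:v},
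\begin{equation*}
t\tfrac{\dd}{\dd t}\langle f\cdot P\rangle_{u_0}\ge(c-C\epsilon_0)\|u_0\|^2-\mathsf r_1,\qquad\mathsf r_1\in L^2_* .
\end{equation*}
For small $\epsilon_0$ this is impossible, because $\langle f\cdot P\rangle_{u_0}$ is bounded and $\|u_0\|\to\|\psi\|>0$. Thus $B$ is compressed. Finally
\begin{equation*}
t^{2\nu}\langle\vE^2\rangle_{u_0}\le C\big(\|vu_0\|^2+\langle|q|\rangle_{u_0}\big),
\end{equation*}
and by \eqref{eq:v} this tends to zero along a sequence.
\end{proof}

\subsection{Bound for a compressed cluster}

\begin{lemma}\label{lem:adiab}
Suppose that $B$ is compressed and that $t^{2\nu}\vE^2\to0$ on $u$ along a sequence of times. Let $\nu<\kappa<\min\{\alpha_B,s+\mu\}$. There is $\epsilon_0>0$ such that if $|q|\le\epsilon_0$ on $\supp u$, then
\begin{equation*}
\chi(t^{2\kappa}\vE^2)u-u\to0 .
\end{equation*}
If in addition $\max\{s,\nu\}<s'<\min\{2\kappa-\nu,s^*\}$, there is an $s$-prepared vector supported in $|x|\le Ct^{1-s'}$.
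\end{lemma}

\begin{proof}
Put $\pi=p-\alpha_Bx/t$ and $c_B=\alpha_B(1-\alpha_B)$. We add to $W$ the radial function which vanishes for $|q|\le\epsilon_0$ and has the gradient $c_Bt^{-2}(1-\chi(|q|/\epsilon_0))x$. This does not affect the equation for $u$. With $e$ regarded as a constant, and away from the walls,
\begin{align*}
\bD\pi&=-\alpha_B\pi-t^{-\nu}e\nabla d+c_B\chi(|q|/\epsilon_0)\,x/t+\vO(t^{-\mu-s}),\\
\bD(t^{-1-\nu}e\,d)&=t^{-\nu}e\nabla d\cdot\pi-2\alpha_Bt^{-1-\nu}e\,d .
\end{align*}
In the second line we used $1+\nu=3\alpha_B$. As for $v^2$, the derivative of $\pi^2$ has no boundary term. So $Q=t^{2\kappa}\vE^2$ obeys \eqref{eq:DQ} with
\begin{equation*}
c=2(\kappa-\alpha_B)<0,\qquad K=c_Bt^{2\kappa-1}\Re\big(\chi(|q|/\epsilon_0)\,x\cdot\pi\big),
\end{equation*}
and with $\pm K'\le Ct^{\kappa-\mu-s}(Q+1)$. For $|q|\le2\epsilon_0$ we have $x^2/t^2\le C\epsilon_0t^{-1-\nu}e\,d$. Therefore $\pm K\le C\sqrt{\epsilon_0}\,Q$. The field in $K$ is radial, so the form $[K,Q]$ is bounded by $Ct^{2\kappa-1}(Q+1)$. For small $\epsilon_0$, Lemma \ref{lem:add} applies with $\lambda=2(\kappa-\nu)$. This gives the first assertion.

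Up to a phase and a dilation by a factor comparable to $t^{\alpha_B}$, the operator $\vE^2$ equals $|e|^{2/3}t^{-2\alpha_B}h_B$. By Lemma \ref{lem:airy}, $\chi(Q)u$ decays exponentially in $|x|/t^{\alpha_B}$ beyond $|x|=Ct^{1+\nu-2\kappa}$. Since $1+\nu-2\kappa<1-s'$, its $H^1$-norm in $x$ over $\{|x|\ge t^{1-s'}\}$ decays faster than any power of $t$. So $\chi(t^{2s'-2}x^2)\chi(Q)u$ is the desired vector.
\end{proof}

\subsection{Proof of Proposition \ref{prop:size}}

Let first $s<\mu$. Then the second assertion is empty. The vector $\psi_a$ is admissible, and $\nabla W=\vO(t^{-1-\mu})$ everywhere. So the proof of Lemma \ref{lem:weak} applies to one cluster after another, with $s<\kappa<\mu$ and with $s$ in place of $s'$. This gives the first assertion.

Suppose the proposition holds for $s$. Let $s<s'<s^*$, with $s'$ not a multiple of $\mu$. We start from an $s$-prepared vector and treat the clusters one at a time.
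\begin{itemize}
\item If $\nu_B>s'$, we use Lemma \ref{lem:weak}.
\item If $\nu_B<s'$, we choose $\kappa$ with $(\nu_B+s')/2<\kappa<\min\{\alpha_B,s+\mu\}$. This is possible, since $s'<1/2<(2-\nu_B)/3$ and $s'<s+\mu$. Then we use Lemma \ref{lem:adiab}. For $\nu_B>s$ its hypotheses are supplied by Lemma \ref{lem:crit}. For $\nu_B<s$ they follow from the induction hypothesis, since then $|q|\le Ct^{\nu_B-s}$ on the support.
\end{itemize}
All new cutoffs have order less than $s^*$. So the proposition holds for $s'$. Any given exponent below $1/2$ is reached in finitely many steps. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

By Sections \ref{sec:hard}--\ref{sec:local} it remains to show that a vector $\psi$ as in \eqref{eq:setting} belongs to $\bigoplus_\beta\ran(W_\beta)$. We apply Proposition \ref{prop:size} with $s>\max\{\mu,1/2-\mu\}$, so that $s^*=1/2$. By Lemma \ref{lem:Y} \ref{Y1} there is $\kappa\in(1/2,2/3)$ such that
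\begin{equation}\label{eq:zfinal}
t^\kappa z\to0\quad\text{on }\psi_a .
\end{equation}

\Step{I} We show that $j_B=0$ for all $B$. Otherwise $E_{B,0}=F_B$ vanishes on $\Sigma$ for some $B$. Let $\omega$ translate this cluster. By \eqref{eq:zfinal} and Lemma \ref{lem:Y} \ref{Y3} with $\gamma=E_{B,0}$,
\begin{equation*}
(\omega\cdot\nabla E_{B,0})(y/t)\to0\quad\text{on }\psi_a .
\end{equation*}
On $\Sigma$ this function is a non-zero multiple of $\partial^2U/\partial x_c^2$, where $c$ is the charge of $B$. This derivative is strictly positive, because there is another charge. In view of \eqref{eq:apriori} we get $\psi=0$, which is a contradiction.

Hence $\nu_B=\mu<s$ for all $B$. By Proposition \ref{prop:size} all these clusters are compressed. So they are trains, and $\Sigma\subseteq O_a$.

\Step{II} For $y/t$ near $\Sigma$ we now have
\begin{equation*}
\vE_B^2=\tfrac12(p_B-\alpha x^B/t)^2+F_B(y)d_B .
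\end{equation*}
The joint eigenfunctions of these operators are $\e^{\ii\alpha|x^a|^2/(2t)}\varphi_\beta(y,\cdot)$, where $\beta$ runs over the channels on $a$. The eigenvalues are $\lambda_B|F_B(y)|^{2/3}$, and they are comparable to $\lambda_Bt^{-2\alpha}$.

Fix a small $\epsilon>0$. Let $\Pi_t$ be the projection, fibered over $y$, onto the span of those eigenfunctions for which all $\lambda_B\le t^\epsilon$. Let $\zeta\in C_{\rm c}^\infty(O_a)$ equal one near $\Sigma$ and be supported close to it. Since $\alpha<s+\mu$, Lemma \ref{lem:adiab} applies with any exponent in $(\mu,\alpha)$. Together with \eqref{eq:zfinal} this shows that
\begin{equation}\label{eq:approx}
\phi_T:=\Pi_T\,\zeta(y/T)\,\chi(T^{2\kappa}z^2)\,\psi_a(T)=\e^{-\ii TH_{\rm D}}\psi+o(1)\quad\text{as }T\to\infty .
\end{equation}

\Step{III} We expand
\begin{equation*}
\phi_T=\sum_\beta\e^{\ii S_\beta+\ii\alpha|x^a|^2/(2T)}\,T^{-n_a/2}f_{\beta,T}(\eta)\,\varphi_\beta .
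\end{equation*}
By Lemma \ref{lem:airy} there are at most $CT^{C\epsilon}$ terms, and $\phi_T=\sum_\beta\tilde J_\beta(T)f_{\beta,T}+o(1)$. The $f_{\beta,T}$ are supported in a fixed compact subset of $O_a$.

We estimate their derivatives. A derivative with respect to $y/T$ costs a factor $T^{1-\kappa}$ on $\e^{-\ii S}\chi(T^{2\kappa}z^2)\psi_a(T)$. It costs $T^{1-2\alpha+\epsilon}$ on $\e^{\ii(S-S_\beta)}$, and $T^{C\epsilon}$ on $\varphi_\beta$. Since $\kappa<2\alpha$,
\begin{equation*}
\|f_{\beta,T}\|_{H^j}\le CT^{j(1-\kappa)+C\epsilon},\qquad j=0,1,2 .
\end{equation*}
The constants in the exponents do not depend on $\epsilon$. Now \eqref{eq:approx} and Lemma \ref{lem:cook} give
\begin{equation*}
\Big\|\psi-\sum_\beta W_\beta f_{\beta,T}\Big\|\le o(1)+CT^{C\epsilon}\big(T^{-\delta}+T^{1/3-\kappa}+T^{1-2\kappa}\big).
\end{equation*}
Since $\kappa>1/2$, the right-hand side tends to zero if $\epsilon$ is small enough. Thus $\psi$ lies in the closed span of the ranges, and \eqref{eq:complete} is proved. \qed

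\end{document}
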